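\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Br}{{\rm Br}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Gal}{{\rm Gal}}

\begin{document}

\title{Supersingular Fermat cubics are stably rational in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\subsection*{Introduction.}

A variety is stably rational if its product with some projective space is
rational. Smooth cubic threefolds are never rational: this was proved over
$\mathbb{C}$ by Clemens and Griffiths \cite{Clemens}, by means of the Fano
surface of lines, and in odd characteristic by Murre \cite{Murre}. Stable
rationality depends on the cubic. A very general complex cubic threefold is
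not stably rational, by Engel, de Gaay Fortman and Schreieder \cite{EGFS},
whereas Tschinkel and Zhang \cite{TZ} have found stably rational examples.

The Fermat cubic threefold is the member $\lambda=0$ of the family
\[
F_{\lambda}=\{x_{1}^{3}+x_{2}^{3}+x_{3}^{3}-3\lambda x_{1}x_{2}x_{3}+x_{4}^{3}+x_{5}^{3}=0\},\qquad\lambda^{3}\neq1.
\]
Let $E_{\lambda}$ be the plane cubic $F_{\lambda}\cap\{x_{4}=x_{5}=0\}$. The
Fano surface of $F_{\lambda}$, studied over $\mathbb{C}$ by Roulleau
\cite{Roulleau}, contains $12$ elliptic curves ($30$ in the Fermat case). Its
Albanese variety is isogenous to $E_{0}^{3}\times E_{\lambda}^{2}$, and its
Picard number is maximal exactly when $E_{\lambda}$ is isogenous to $E_{0}$.
The usual obstructions to stable rationality vanish for these cubics:
Colliot-Th\'el\`ene \cite{CT} proved that they are universally
$CH_{0}$-trivial, and Yang, Yu and Zhu \cite{YYZ} gave unirational
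parametrizations of coprime degrees of the Fermat cubic threefold. To our
knowledge, it was not known in any characteristic whether the Fermat cubic
threefold is stably rational. Our main result is:

\begin{thm}
\label{thm:Fermat}Let $p$ be an odd prime with $p\equiv2\pmod 3$ and let $k$
be a field containing $\mathbb{F}_{p^{2}}$. Let $n\geq3$, let $G$ be a
non-zero cubic form in $n-2$ variables over $k$, and let
\[
X=\{x_{1}^{3}+x_{2}^{3}+x_{3}^{3}+x_{4}^{3}+G(x_{5},\dots,x_{n+2})=0\}\hookrightarrow\mathbb{P}^{n+1}.
\]
Then $X\times\mathbb{P}^{4}$ is rational over $k$.\\
In particular, the Fermat cubic of every dimension $n\geq3$ is stably
rational over $k$, and the Fermat cubic threefold is stably rational but not
rational.
\end{thm}

Fermat cubics of even dimension are classically rational; for Fermat cubics
the content of the theorem lies in the odd dimensions. The primes
$p\equiv2\pmod 3$ are those at which $E_{0}$ is supersingular. Shioda and
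Katsura \cite{SK} showed that supersingular Fermat surfaces are unirational,
and Theorem \ref{thm:Fermat} can be seen as a counterpart of that result for
stable rationality.

Our second result concerns the whole family $F_{\lambda}$.

\begin{thm}
\label{thm:twelve}Let $k$ be an algebraically closed field of odd
characteristic $p\equiv2\pmod 3$. If $E_{\lambda}$ is supersingular, then
$F_{\lambda}$ is stably rational.
\end{thm}

In other words, in characteristic $p\geq5$, the cubic $F_{\lambda}$ is stably
rational whenever $E_{0}^{3}\times E_{\lambda}^{2}$ is supersingular.

The first stably rational, non-rational threefolds were constructed by
Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS}. Like
the cubics of \cite{TZ}, they come with a fibration whose generic fibre is a
stably rational surface. Here we use two fibrations. The Fermat cubic
threefold is fibred in Ch\^atelet surfaces, and the Frobenius map allows us
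to replace the generic fibre by another Ch\^atelet surface without changing
its stable birational class. The new total space is a singular quartic double
solid. It has a second fibration, whose generic fibre is one of the surfaces
of \cite{BCSS}. The rationality of torsors, on which every step rests, is an
idea of \cite{BCSS}, \cite{CSS} and \cite{TZ}. We prove the case that we
need, since we work in positive characteristic.

The argument uses the Frobenius map in an essential way. It does not decide
whether the Fermat cubic threefold is stably rational in characteristic $0$,
in characteristic $2$, or in characteristic $p\equiv1\pmod 3$.

\section{Preliminaries on Ch\^atelet surfaces.}

\subsection{Notation.}

All fields have characteristic different from $2$ and $3$. Let $K$ be a field
and $d\in K^{*}$. For a $K$-algebra $A$ we put $A_{d}=A[T]/(T^{2}-d)$. We
denote by $\zeta\mapsto\bar{\zeta}$ the conjugation of $A_{d}$ over $A$, and
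we put $N(\zeta)=\zeta\bar{\zeta}$ and $\Tr(\zeta)=\zeta+\bar{\zeta}$. A
finite $K$-algebra is regarded as an affine space over $K$.

The conic $N(y)=b$, where $y\in K_{d}$ and $b\in K^{*}$, has Brauer class
$(d,b)\in\Br(K)$. Two smooth conics with the same class are birational. A
conic with a point is rational, and so are its Weil restrictions.

For a monic separable polynomial $P\in K[x]$ of degree $3$, we consider the
Ch\^atelet surface
\[
S(d,P)=\{(x,y)\in\mathbb{A}^{1}\times K_{d}\,:\,N(y)=P(x)\neq0\}.
\]
If $\theta$ is the class of $x$ in $A=K[x]/(P)$, then $P(x)=\Nm(x-\theta)$.
Here $\Nm$ is the norm from $A$ to $K$, or from $A_{d}$ to $K_{d}$; it
commutes with $N$.

\subsection{A rationality lemma.}

Let $L$ be a field, $d\in L^{*}$, and let $A=L[\theta]$ be an \'etale
$L$-algebra of degree $3$. For $\alpha\in A^{*}$, we define the $L$-variety
\[
V(\theta,\alpha)=\{(x,\zeta)\in\mathbb{A}^{1}\times A_{d}^{*}\,:\,x-\theta=\alpha N(\zeta)\}.
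\]
It is a torsor under a $3$-dimensional torus over an open subset of
$\mathbb{A}^{1}$, hence it is geometrically integral of dimension $4$. The
following lemma is a variant of the rationality results of \cite{BCSS} and
\cite{CSS}.

\begin{lem}
\label{lem:torsor}Suppose that $V(\theta,\alpha)$ has an $L$-point, or that
$\alpha=1$. Then $V(\theta,\alpha)$ is rational over $L$.
\end{lem}

\begin{proof}
Let $c_{1},c_{2}:A_{d}\rightarrow L_{d}$ be the coefficients of $\theta$ and
$\theta^{2}$ in the basis $1,\theta,\theta^{2}$. On the free $L_{d}$-module
$H=A_{d}\oplus L_{d}$ of rank $4$, we define two Hermitian forms: for
$v=(\zeta,\zeta_{0})$ and $w=(\eta,\eta_{0})$,
\[
h_{1}(v,w)=c_{1}(\alpha\zeta\bar{\eta})+\zeta_{0}\bar{\eta}_{0},\qquad h_{2}(v,w)=c_{2}(\alpha\zeta\bar{\eta}).
\]
Let $U\subset H$ be the cone $h_{1}(v,v)=h_{2}(v,v)=0$. The variety
$V(\theta,\alpha)$ is the locus of $U$ where $\zeta_{0}=1$ and $\zeta$ is
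invertible.

The cone $U$ is geometrically irreducible of dimension $6$. Indeed, over
$\bar{L}$, the map $(\zeta,\zeta_{0})\mapsto(N\zeta,N\zeta_{0})$ is a product
of four multiplication maps $\mathbb{A}^{2}\rightarrow\mathbb{A}^{1}$, and
$U$ is the inverse image of a plane of $\mathbb{A}^{4}$ contained in no
coordinate hyperplane. The part of $U$ lying over the torus is irreducible of
dimension $6$. The remaining part has dimension at most $5$, while every
component of $U$ has dimension at least $6$. Consequently $V(\theta,\alpha)$
is birational to the quotient of $U$ by the torus $L_{d}^{*}$.

By hypothesis, $U$ has an $L$-point $v_{0}$ whose first component is
invertible (if $\alpha=1$, take $v_{0}=(1,0)$). The map
\[
\ell=(\ell_{1},\ell_{2}):H\rightarrow L_{d}^{2},\qquad\ell_{j}(w)=h_{j}(v_{0},w),
\]
is then surjective, and it vanishes on $L_{d}v_{0}$. We write
$H=H'\oplus L_{d}v_{0}$, with $H'$ free of rank $3$. For $w\in H'$ and
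$\mu\in L_{d}$, the vector $w+\mu v_{0}$ lies on $U$ if and only if
\[
h_{j}(w,w)+\Tr(\mu\,\ell_{j}(w))=0,\qquad j=1,2.
\]
These are two linear equations in the two coordinates of $\mu$. Their
determinant is not identically zero, since it does not vanish when
$\ell(w)=(1,T)$. Thus the projection $U\rightarrow H'$ is birational. It
commutes with the action of $L_{d}^{*}$, so $V(\theta,\alpha)$ is birational
to the Weil restriction of $\mathbb{P}_{L_{d}}^{2}$, which is rational.
\end{proof}

\subsection{Stable birational equivalences.}

We first recover the theorem of \cite{BCSS}.

\begin{prop}
\label{prop:BCSS}(\cite{BCSS}). If $d$ is the discriminant of $P$ up to a
square, then $S(d,P)\times\mathbb{A}^{3}$ is rational over $K$.
\end{prop}

\begin{proof}
Let $A=K[x]/(P)=K[\theta]$ and let $W$ be the variety of triples
$(x,y,\zeta)$ such that $(x,y)\in S(d,P)$ and $(x,\zeta)\in V(\theta,1)$. The
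generic fibre of $W\rightarrow V(\theta,1)$ is the conic $N(y)=P(x)$, which
has the point $y=\Nm(\zeta)$. By Lemma \ref{lem:torsor}, $W$ is rational.

By the hypothesis on $d$, we have
$P(x)=(x-\theta)(x-\theta')(x-\bar{\theta}')$ for some $\theta'\in A_{d}$.
The generic fibre of $W\rightarrow S(d,P)$ is the Weil restriction of the
conic $N(\zeta)=x-\theta$, which has the point $\zeta=y/(x-\theta')$. Hence
$W$ is birational to $S(d,P)\times\mathbb{A}^{3}$.
\end{proof}

The same lemma serves to compare two surfaces. Let $A$ be an \'etale
$K$-algebra of degree $3$ with two generators $\theta_{1},\theta_{2}$, and
let $P_{1},P_{2}$ be their characteristic polynomials.

\begin{prop}
\label{prop:comparison}Suppose that there exist $R_{1},R_{2}\in K(x)$ such
that
\[
\frac{R_{2}(x)-\theta_{2}}{x-\theta_{1}}\qquad\textrm{and}\qquad\frac{R_{1}(x)-\theta_{1}}{x-\theta_{2}}
\]
are squares of units of $A\otimes K(x)$. Then, for every $d\in K^{*}$, the
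varieties $S(d,P_{1})\times\mathbb{A}^{4}$ and
$S(d,P_{2})\times\mathbb{A}^{4}$ are birational over $K$.
\end{prop}

\begin{proof}
Let $W\subset S(d,P_{1})\times S(d,P_{2})\times A_{d}^{*}$ be defined by
\[
x_{2}-\theta_{2}=(x_{1}-\theta_{1})N(\zeta),\qquad y_{2}=y_{1}\Nm(\zeta).
\]
The equation $N(y_{2})=P_{2}(x_{2})$ follows from these two and from
$N(y_{1})=P_{1}(x_{1})$. Therefore the generic fibre of
$W\rightarrow S(d,P_{1})$ is $V(\theta_{2},x_{1}-\theta_{1})$. A square in
$A\otimes K(x_{1})$ is a norm, so this fibre has a point with
$x_{2}=R_{2}(x_{1})$. By Lemma \ref{lem:torsor}, $W$ is birational to
$S(d,P_{1})\times\mathbb{A}^{4}$. Replacing $\zeta$ by $\zeta^{-1}$ exchanges
the roles of the two surfaces.
\end{proof}

\subsection{A family of cubic surfaces.}

Let $\sigma,b,c\in K^{*}$ with $\sigma^{3}\neq27b$. We define the surface
\[
\Sigma(\sigma,b,c)=\{z_{1}+z_{2}+z_{3}=\sigma,\;z_{1}z_{2}z_{3}=b+cy^{2}\}\subset\mathbb{A}^{4}
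\]
and the polynomial $P_{\sigma,b}(x)=x(x-\sigma)^{2}-4b$, whose discriminant
is $16b(\sigma^{3}-27b)$.

\begin{lem}
\label{lem:Sigma}The surface $\Sigma(\sigma,b,c)$ is birational over $K$ to a
surface $S(-bc,Q)$ such that $K[x]/(Q)\simeq K[x]/(P_{\sigma,b})$. In
particular, the discriminant of $Q$ is $b(\sigma^{3}-27b)$ up to a square.
\end{lem}

\begin{proof}
Put $P=P_{\sigma,b}$, $x=z_{1}$ and $m=z_{2}-z_{3}$. The equations become
\[
xm^{2}+4cy^{2}=P(x).
\]
This is a conic over $K(x)$, of class $(xP,cP)$. The identity
$x(x-\sigma)^{2}-4b=P$ shows that $(xP,-bP)=0$. The class of the conic is
thus $(-bc,xP)$, and the surface is birational to $N(y)=xP(x)$, with $d=-bc$.

Let $\theta_{i}$ be the roots of $P$ and let
$Q(\xi)=\prod_{i}(\xi+4b/\theta_{i})$. For $x=-4b/\xi$ we have
$xP(x)=(4b/\xi^{2})^{2}Q(\xi)$, and the result follows.
\end{proof}

\section{The Fermat cubic.}

\subsection{The Frobenius map.}

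This is the only place where the characteristic plays a role.

\begin{prop}
\label{prop:Frobenius}Let $K$ be a field of characteristic $p\equiv5\pmod 6$
and let $d,g\in K^{*}$. The varieties
\[
S(d,x^{3}+g)\times\mathbb{A}^{4}\qquad\textrm{and}\qquad S(d,x^{3}+g^{-1})\times\mathbb{A}^{4}
\]
are birational over $K$.
\end{prop}

\begin{proof}
Let $A=K[x]/(x^{3}+g)=K[\theta]$. The element $\theta^{-1}$ also generates
$A$, and its characteristic polynomial is $x^{3}+g^{-1}$. Write $p+1=6e$. As
$\theta^{6}=g^{2}$, we have $\theta^{p}=g^{2e}\theta^{-1}$, hence
\[
\frac{x^{p}}{g^{2e}}-\theta^{-1}=\frac{(x-\theta)^{p}}{g^{2e}}=(x-\theta)\left(\frac{(x-\theta)^{(p-1)/2}}{g^{e}}\right)^{2}.
\]
The same identity holds with $(\theta,g)$ replaced by $(\theta^{-1},g^{-1})$.
We conclude by Proposition \ref{prop:comparison}.
\end{proof}

\subsection{Two threefolds.}

In this paragraph, $k$ is a field containing a primitive cube root of unity
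$\omega$, so that $-3$ is a square in $k$. Let $h\in k^{*}$. We consider the
cubic threefold
\[
X_{h}=\{x_{1}^{3}+x_{2}^{3}+x_{3}^{3}+x_{4}^{3}+2hx_{5}^{3}=0\}\subset\mathbb{P}^{4}
\]
and the affine quartic double solid
\[
X_{h}'=\{Y^{2}=1+h^{2}(r^{3}+s^{3})-Z^{2}rs\}\subset\mathbb{A}^{4}.
\]
We put $g=h^{2}(1-t^{3})\in k(t)$.

\begin{lem}
\label{lem:first fibration}a) The function field of $X_{h}$ is
$k$-isomorphic to that of the $k(t)$-surface $S(t,x^{3}+g)$.\\
b) The function field of $X_{h}'$ is $k$-isomorphic to that of the
$k(t)$-surface $S(t,x^{3}+g^{-1})$.
\end{lem}

\begin{proof}
a) On the chart $x_{1}+x_{2}=2$, we take coordinates $t,x,y,z$ such that
\[
x_{1},x_{2}=1\pm\frac{y}{h\sqrt{-3}},\qquad x_{3},x_{4}=-t\pm\frac{z}{h\sqrt{-3}},\qquad x_{5}=\frac{x}{h}.
\]
Then $x_{1}^{3}+x_{2}^{3}=2-2y^{2}/h^{2}$ and
$x_{3}^{3}+x_{4}^{3}=-2t^{3}+2tz^{2}/h^{2}$. The equation of $X_{h}$ becomes
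$y^{2}-tz^{2}=x^{3}+g$.

b) In the equation $y^{2}-tz^{2}=x^{3}+g^{-1}$, put $x=1/u$. The element
\[
u^{4}g=(hu^{2})^{2}-t(htu^{2})^{2}
\]
is a norm, so we may multiply the right hand side by it. We obtain the
birational model
\[
y^{2}-tz^{2}=u^{4}+h^{2}u(1-t^{3}).
\]
We divide by $u^{4}$ and make the birational change of variables
\[
r=-\frac{t}{u},\qquad s=\frac{1}{u},\qquad Z=\frac{z}{u},\qquad Y=\frac{y}{u^{2}}.
\]
Since $tz^{2}/u^{4}=-Z^{2}rs$, this gives the equation of $X_{h}'$.
\end{proof}

The fibration of $X_{h}'$ used above is given by $t=-r/s$. We now use the
function $Z$ instead.

\begin{prop}
\label{prop:second fibration}The variety $X_{h}'\times\mathbb{A}^{3}$ is
rational over $k$.
\end{prop}

\begin{proof}
We regard $X_{h}'$ as a surface over $K=k(Z)$. Let
\[
w=\frac{Z^{2}}{3h^{2}},\qquad z_{i}=w+\omega^{i}r+\omega^{-i}s\quad(i=1,2,3).
\]
Then $z_{1}+z_{2}+z_{3}=3w$ and $z_{1}z_{2}z_{3}=w^{3}+r^{3}+s^{3}-3wrs$, and
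the equation of $X_{h}'$ reads
\[
Y^{2}=1+h^{2}(z_{1}z_{2}z_{3}-w^{3}).
\]
Our surface is therefore $\Sigma(\sigma,b,c)$, with
\[
\sigma=3w,\qquad b=w^{3}-h^{-2},\qquad c=h^{-2}.
\]
We have $b\neq0$ and $\sigma^{3}-27b=27c\neq0$. By Lemma \ref{lem:Sigma}, the
surface is birational to $S(-bc,Q)$, where $Q$ has discriminant $27bc$ up to
a square. As $-27$ is a square, Proposition \ref{prop:BCSS} applies: the
product of the surface with $\mathbb{A}^{3}$ is rational over $k(Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Fermat}.}

We have $p\equiv5\pmod 6$ and $\omega\in\mathbb{F}_{p^{2}}$. Let $k'$ be any
field containing $\mathbb{F}_{p^{2}}$ and let $h$ be a non-zero element of
$k'$. By Lemma \ref{lem:first fibration} and by Proposition
\ref{prop:Frobenius} over $k'(t)$, the varieties $X_{h}\times\mathbb{A}^{4}$
and $X_{h}'\times\mathbb{A}^{4}$ are birational over $k'$. By Proposition
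\ref{prop:second fibration}, $X_{h}\times\mathbb{A}^{4}$ is rational over
$k'$.

Now take $k'=k(u_{1},\dots,u_{n-3})$, with $u_{i}=x_{5+i}/x_{5}$, and
\[
2h=G(1,u_{1},\dots,u_{n-3})\neq0.
\]
The function field of $X$ over $k$ is the function field of $X_{h}$ over
$k'$. Since $k'$ is purely transcendental over $k$, the variety
$X\times\mathbb{P}^{4}$ is rational over $k$. Finally, the Fermat cubic
threefold is not rational, by Murre's theorem \cite{Murre} on smooth cubic
threefolds in characteristic different from $2$. $\Box$

\begin{rem}
The function $t=-(x_{3}+x_{4})/(x_{1}+x_{2})$ defines the pencil of
hyperplane sections spanned by two cones. For the Fermat cubic, the common
line of these cones is the intersection point of the elliptic curves
$E_{12}^{1}$ and $E_{34}^{1}$ of the Fano surface, in the notation of
\cite{Roulleau}. The identity in the proof of Proposition
\ref{prop:Frobenius} comes from an isogeny of $E_{0}$ of odd degree which
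intertwines $\omega$ and $\omega^{-1}$. No such isogeny exists when the
endomorphism ring of $E_{0}$ is commutative.
\end{rem}

\section{The cubics whose Fano surface contains $12$ elliptic curves.}

In this section, $k$ is algebraically closed. We join $F_{\lambda}$ to the
Fermat cubic by a chain of isogenies of degree $3$.

\subsection{Maps of odd degree between Ch\^atelet surfaces.}

Let $K=k(a)$. Let $S=S(d,Q)$ and $S'=S(d',Q')$ be two Ch\^atelet surfaces
over $K$. We suppose that $Q$ and $Q'$ have the same splitting field $M$,
with $\Gal(M/K)=\mathfrak{S}_{3}$, and we denote by $K(\sqrt{\delta})$ the
quadratic subfield of $M$.

\begin{prop}
\label{prop:odd degree}Suppose that $d$ is not a square in $M$, that
$dd'\delta$ is a square in $K$, and that there exist dominant rational maps
of odd degree $S\dashrightarrow S'$ and $S'\dashrightarrow S$ over $K$. Then
$S$ and $S'$ are stably birational over $K$.
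\end{prop}

\begin{proof}
There is a unique Galois equivariant bijection
$\theta_{i}\leftrightarrow\theta_{i}'$ between the roots of $Q$ and those of
$Q'$. Over $M$, the elements $d$ and $d'$ differ by a square. We put
\[
\beta_{i}=(d,x-\theta_{i})\in\Br(M(S)),\qquad\beta_{i}'=(d',x'-\theta_{i}')\in\Br(M(S')).
\]
The conic bundle $S_{M}\rightarrow\mathbb{P}^{1}$ has four degenerate fibres,
over $\theta_{1},\theta_{2},\theta_{3},\infty$, each with residue $d$. By the
description of the Brauer group of a conic bundle (\cite{CS}, \S 11.3), the
unramified classes of $M(S)$ killed by $2$ correspond, modulo $\Br(M)$, to
the even subsets of these four points up to complement. By Tsen's theorem,
$\Br(M)=0$. Thus $\beta_{1},\beta_{2},\beta_{3}$ are the three unramified
classes of order $2$, and similarly for $S'$.

Let $\varphi:S\dashrightarrow S'$ be dominant of odd degree. The pull-back
$\varphi^{*}$ preserves unramified classes, is injective on the $2$-torsion
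and is Galois equivariant. Hence $\varphi^{*}\beta_{i}'=\beta_{i}$.

Let $\Omega$ be the function field of $S\times S'$. Let $W$ be the Weil
restriction, from $M\otimes\Omega$ to $\Omega$, of the conic of class
\[
\beta_{1}+\beta_{1}'=(d,(x-\theta_{1})(x'-\theta_{1}')).
\]
The situation is symmetric in $S$ and $S'$. It is therefore enough to prove
that the field $\Omega(W)$ is stably rational over $L=K(S)$.

The map $\varphi$ defines a point $(x_{0},y_{0})$ of $S'(L)$. Let
$A=L(\theta_{1}')$ and $\alpha=x_{0}-\theta_{1}'$. From now on, $N$ is
relative to $d'$. Let $R$ be the $L$-variety of triples $(x',y',\zeta)$ such
that $(x',y')\in S'$ and $(x',\zeta)\in V(\theta_{1}',\alpha)$. The variety
$V(\theta_{1}',\alpha)$ has the point $(x_{0},1)$, so it is rational by Lemma
\ref{lem:torsor}. The generic fibre of $R\rightarrow V(\theta_{1}',\alpha)$
is a conic with the point $y'=y_{0}\Nm(\zeta)$. Hence $R$ is rational over
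$L$.

On the other hand, the generic fibre $W_{1}$ of $R\rightarrow S_{L}'$ is the
Weil restriction to $\Omega$ of the conic of class
\[
\gamma=(d',\alpha(x'-\theta_{1}'))\in\Br(A\otimes_{L}\Omega).
\]
The restriction of $\gamma$ to $M\otimes\Omega$ is
$\varphi^{*}\beta_{1}'+\beta_{1}'=\beta_{1}+\beta_{1}'$. Its corestriction to
$\Omega$ is $(d',Q'(x_{0})Q'(x'))=0$.

The first fact shows that $W$ has a point over $\Omega(W_{1})$. Let us show
that $W_{1}$ has a point over $\Omega'=\Omega(W)$. Put
$B=A\otimes_{L}\Omega'$. The class $\gamma_{B}$ is split by
$M\otimes\Omega'=B(\sqrt{\delta})$, so $\gamma_{B}=(\delta,u)$ for some
$u\in B^{*}$. Taking the corestriction, we get $(\delta,\Nm\,u)=0$. The
element $\Nm(u)/u$ is the product of the two other conjugates of $u$, so it
is a norm from $B(\sqrt{\delta})$ to $B$. Therefore
$\gamma_{B}=(\delta,\Nm\,u)=0$.

As $W$ and $W_{1}$ are Weil restrictions of conics, the product
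$W\times_{\Omega}W_{1}$ is rational over each of its factors. Since
$\Omega(W_{1})=L(R)$ is rational over $L$, the field $\Omega(W)$ is stably
rational over $L$.
\end{proof}

\subsection{Isogenies of degree $3$.}

For an elliptic curve $E=\{f=0\}\subset\mathbb{P}^{2}$, let
\[
F(E)=\{f(x_{1},x_{2},x_{3})+x_{4}^{3}+x_{5}^{3}=0\}.
\]
Up to isomorphism, it depends only on the $j$-invariant of $E$. We have
$F_{\lambda}=F(E_{\lambda})$.

\begin{prop}
\label{prop:isogeny}Let $C\subset E$ be a subgroup of order $3$. The cubics
$F(E)$ and $F(E/C)$ are stably birational.
\end{prop}

\begin{proof}
We take a flex as origin. The points of $C$ are three collinear flexes. If
their tangents are concurrent, then $E$ is the Fermat curve and $C$ is the
kernel of $1-\omega$; in that case $E/C\simeq E$. Otherwise, we take these
tangents as coordinate lines, and $E$ is the curve
\[
E(\kappa)=\{z_{1}z_{2}z_{3}=\kappa(z_{1}+z_{2}+z_{3})^{3}\},\qquad\kappa\neq0,\tfrac{1}{27}.
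\]

On the plane $z_{1}+z_{2}+z_{3}=1$, put
$u=z_{1}+\omega z_{2}+\omega^{2}z_{3}$ and
$v=z_{1}+\omega^{2}z_{2}+\omega z_{3}$. We have
$27z_{1}z_{2}z_{3}=1+u^{3}+v^{3}-3uv$. Consequently, the functions
\begin{equation}
z_{1}'=\frac{u^{2}}{3v},\qquad z_{2}'=\frac{v^{2}}{3u},\qquad z_{3}'=\frac{1-27z_{1}z_{2}z_{3}}{3uv}\label{eq:isogeny}
\end{equation}
satisfy
\[
z_{1}'+z_{2}'+z_{3}'=1,\qquad z_{1}'z_{2}'z_{3}'=\tfrac{1}{27}-z_{1}z_{2}z_{3}.
\]
Since $u^{3}=27(z_{1}')^{2}z_{2}'$ and $v=u^{2}/(3z_{1}')$, the map
(\ref{eq:isogeny}) is birationally the quotient by the cyclic permutation of
the $z_{i}$. That permutation has no fixed point on $E(\kappa)$ and permutes
the points of $C$, so it is the translation by a generator of $C$. Hence
$E/C\simeq E(\frac{1}{27}-\kappa)$.

The binary form $x_{4}^{3}+x_{5}^{3}$ is equivalent to $-a^{3}-ay^{2}$. The
function field of $F(E)$ is thus that of the surface
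\[
\Sigma=\Sigma(1,b,a),\qquad b=\kappa+a^{3},
\]
over $K=k(a)$. Likewise, after changing the sign of $a$, the function field
of $F(E/C)$ is that of $\Sigma'=\Sigma(1,b',-a)$, where $b'=\frac{1}{27}-b$.
The formulas (\ref{eq:isogeny}), with $y$ unchanged, define rational maps of
degree $3$ from $\Sigma$ to $\Sigma'$ and from $\Sigma'$ to $\Sigma$.

By Lemma \ref{lem:Sigma}, $\Sigma$ and $\Sigma'$ are birational to
Ch\^atelet surfaces with $d=-ab$ and $d'=ab'$. Let us check the other
hypotheses of Proposition \ref{prop:odd degree}. We have
\[
P_{1,b'}(x)=-P_{1,b}(\tfrac{4}{3}-x),
\]
so the two splitting fields coincide; call this field $M$. The polynomial
$P_{1,b}=x(x-1)^{2}-4\kappa-4a^{3}$ is irreducible, because
$x(x-1)^{2}-4\kappa$ is not a cube in $k(x)$. Its discriminant is
$\delta=bb'$ up to a square, and $\delta$ has six simple roots. Thus
$\Gal(M/K)=\mathfrak{S}_{3}$, and $dd'\delta$ is a square. Finally, $M/K$ is
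unramified at $a=0$, where $d$ has a simple zero, so $d$ is not a square in
$M$. Proposition \ref{prop:odd degree} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:twelve}.}

As $p\equiv2\pmod 3$, the Fermat curve $E_{0}$ is supersingular. For a prime
$\ell\neq p$, any two supersingular elliptic curves over $k$ are joined by a
chain of isogenies of degree $\ell$ (\cite{Mestre}, \cite{Kohel}). We take
$\ell=3$. By Proposition \ref{prop:isogeny}, $F_{\lambda}$ is stably
birational to $F_{0}$, and $F_{0}$ is stably rational by Theorem
\ref{thm:Fermat}. $\Box$

\end{document}
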